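\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Endpoint summability of commutators]
{Endpoint summability of commutators in dimension $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an invariant subspace of the $d$-shift $(S_1,\dots,S_d)$ of
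finite rank, generated by vector functions holomorphic near the closed
unit ball, and let $n\geq1$ be the dimension of the set on which the
generators fail to span. We show that the $j$th singular value of
$P_MS_i-S_iP_M$ is $O(j^{-1/(2n)})$, which is best possible for each
$n<d$. We also show that these commutators always belong to $\cL^p$ for
$p>2d-2$, the best range that depends only on $d$.

It follows that the self-commutators of the quotient belong to weak
$\cL^n$. This is the endpoint form of the Arveson--Douglas conjecture,
with no assumption of homogeneity, algebraicity, smoothness or
transversality.
\end{abstract}
\maketitle

\section{Introduction}

This paper gives sharp bounds for the singular values of $[P_M,S_i]$ when
$M$ is an invariant subspace of the $d$-shift whose generators continue
holomorphically across the unit sphere. Their zero set may be singular,
nonreduced, or tangent to the sphere.

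We begin with the history of the question. Arveson \cite{Arv} proved that
$[P_M,S_i]\in\cL^p$ for $p>2d$ when $M$ is generated by monomials, in
order to show that the quotient $d$-tuple is Fredholm. He conjectured
compactness for homogeneous polynomial generators (Conjecture A) and for
arbitrary polynomial generators (Conjecture B). Douglas \cite{Dou}
proposed that the degree of summability is governed by the dimension
$\kappa$ of the zero variety. After many partial results, notably
\cite{GW,EE}, the homogeneous problem was recently settled by Bruce and
Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}, with a weak type
bound at the critical exponent.

The strongest ungraded result known to us is \cite[Theorem 1.2]{DFT2},
which contains Conjecture B: for polynomial generators,
$[P_M,S_i]\in\cL^p$ for every $p>2\kappa$. Its authors point out that it
does not give the weak type endpoint, which they verify for one family of
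ideals in four variables. For generators that are not polynomials, the
results we know of concern varieties that are smooth and transversal at
the sphere, or suitable unions of them (see \cite{DTY,DW} and the account
in \cite{BD}), or principal submodules of Bergman and Hardy spaces (see
\cite{DGW}).

We go beyond \cite{DFT2} in three respects. We prove the endpoint bound in
general. We admit all generators holomorphic near the closed ball. And
when the quotient has full support we lower the exponent from $2d$ to the
optimal value $2d-2$.

\begin{rem}[Sources of the method]
No theorem of \cite{BD,DFT1,DFT2} is used below, but several ideas are
theirs. Compactness of rescaled modules with a fixed Hilbert function, and
the resulting uniform division, are basic to \cite{BD,DFT1}; patching
local solutions through a resolution is used in \cite{DFT1}. In
\cite{DFT2} it is shown that limit modules are invariant under normal
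translation away from a horizontal exceptional set, and that set is
handled by holomorphic approximation of $\bar z_i$. Our integral formula
uses Andersson's formalism \cite{And}, Lemma \ref{L:step} is an iteration
of Campanato type, Lemma \ref{L:uv} is modelled on the classical
constructions of peak functions, and the trace estimate for Theorem
\ref{T:B} is of Berger--Shaw type \cite{BS}.

The main new points are the passage to the graph of the generating matrix,
which removes algebraicity, and Propositions \ref{P:A} and \ref{P:B},
which lose nothing at the endpoint.
\end{rem}

\section{Statement of Results}

Fix $d\geq2$ and $s>0$. Let $\B$ be the open unit ball of $\C^d$ and let
$H_s$ be the Hilbert space with reproducing kernel $(1-\ip zw)^{-s}$. Thus
$H_1$ is the Drury--Arveson space, $H_d$ is the Hardy space and $H_{d+1}$
is the Bergman space. Let $S_i$ be multiplication by $z_i$ on
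$H_s\otimes\C^r$; for $s=1$ this is the $d$-shift of rank $r$.

Let $M\subseteq H_s\otimes\C^r$ be the closed invariant subspace generated
by any set of functions, each holomorphic near $\overline\B$. The ring
$\cO(\overline\B)$ is Noetherian \cite{Fri}, and its elements are limits
of polynomials in multiplier norm. So finitely many of the generators
suffice, and we take them as the columns of an $r\times\ell$ matrix $G$.
Put
$$
V=\{z:\operatorname{rank}G(z)<r\},\qquad
n=\max\{\dim_zV:z\in V\cap\overline\B\}.
$$
For polynomial generators $n\leq\kappa$. If $V$ misses $\overline\B$ or
$n=0$, then $M$ has finite codimension, so we assume $n\geq1$.

We write $\sigma_j(X)$ for the singular values of $X$, and
$\cL^{p,\infty}$ for the ideal of compact operators with
$\sigma_j(X)=O(j^{-1/p})$.

\begin{thm}\label{T:A}
$P_MS_i-S_iP_M\in\cL^{2n,\infty}$ for $1\leq i\leq d$.
\end{thm}

\begin{thm}\label{T:B}
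Whatever the value of $n$, $P_MS_i-S_iP_M\in\cL^p$ for $1\leq i\leq d$ and
every $p>2d-2$.
\end{thm}

\begin{cor}\label{C}
Let $\bar T=(T_1,\dots,T_d)$ be the compression of $(S_1,\dots,S_d)$ to
$M^\perp$. Then
\begin{enumerate}
\item[(i)] the commutator ideal of the unital $*$-algebra generated by
$\bar T$ lies in $\cL^{n,\infty}$, and
\item[(ii)] the Dirac operator of $\bar T$ is Fredholm.
\end{enumerate}
\end{cor}

\begin{rem}[Sharpness]
Let $1\leq n<d$ and let $M\subseteq H_s$ be generated by
$z_{n+1},\dots,z_d$. The nonzero singular values of $[P_M,S_d]$ are
$(l+s)^{-1/2}$, $l\geq0$, with multiplicity $\binom{l+n-1}{n-1}$. Hence
$\sigma_j\asymp j^{-1/(2n)}$, and Theorem \ref{T:A} cannot be improved.
The case $n=d-1$ shows that Theorem \ref{T:B} fails for $p=2d-2$. These
examples and $M=\{0\}$ also show that Corollary \ref{C}(i) is sharp for
$2\leq n\leq d$, since $\sum_i[T_i^*,T_i]\asymp(l+1)^{-1}$ in degree $l$.
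\end{rem}

\section{Proofs}

By symmetry it suffices to study $[P_M,S_1]^*=QS_1^*P_M$, where
$Q=\mathbf1-P_M$. Fix $R_0>1$ such that $G$ is holomorphic, and
$\dim V\leq n$, near $\{|z|\leq R_0\}$, and replace $V$ by its
intersection with that ball. Constants may depend on $G$ and $s$. We put
$$
\rho(z)=1-|z|^2,\qquad d\nu=\rho^{-d-1}d\mathrm{vol},\qquad
N=\sum z_i\partial_i,\qquad\Lambda=1+N.
$$
Balls in the Bergman metric are denoted $\beta(a,c)$, and $\cP_k$ is the
space of polynomials of degree at most $k$. A \emph{dyadic} number is an
integer power of $2$.

For real $t$ let $\|f\|_t=\|\Lambda^{(1-t)/2}f\|_{H_1}$. Then
$\|\cdot\|_s$ is equivalent to the norm $\|\cdot\|$ of $H_s$, we have
$S_i^*=(N+s)^{-1}\partial_i$, and
\begin{equation}\label{E:norm}
\|f\|_t^2\asymp\int_\B\rho^{t+2m}|\Lambda^mf|^2\,d\nu\qquad(t+2m>d).
\end{equation}
We use the standard geometry of the ball \cite{Rud} freely. On
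$\overline\B$ the function $|1-\ip zw|^{1/2}$ obeys the triangle
inequality and dominates $|z-w|/\sqrt2$. Both $\rho(z)$ and $|1-\ip zw|$
change by bounded factors when $z$ moves a bounded Bergman distance. In
integrals with such weights, the mean value inequality therefore lets us
replace the modulus of a holomorphic function by its supremum over a
Bergman ball of fixed radius.

\subsection{Reduction to three assertions}
In \S\ref{S:approx} we define an exceptional set $\cE\subseteq\B$. Put
$$
\delta(z)=\min\Bigl(1,\inf_{b\in\cE}|1-\ip zb|\Bigr),\qquad
\|f\|_*^2=\|f\|_s^2+\int\rho^s(\rho/\delta)^{2d}|f|^2\,d\nu .
$$
Note that $\rho\leq2\delta$. Let $n'=\min(n,d-1)$.

\begin{prop}\label{P:A}
Let $f\in M$ and $\|f\|_*\leq1$.
\begin{enumerate}
\item[(a)] $QS_1^*f=Qg$ for some $g$ with $\|g\|_{s-1}\lesssim1$.
\item[(b)] For $0<\tau<1$ there is a holomorphic
$p:\{|z|<1+c\tau\}\to\C^\ell$ with $|p|\leq C\tau^{-C}$,
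$\|Gp\|\lesssim1$ and $\|QS_1^*(f-Gp)\|\lesssim\sqrt\tau$.
\end{enumerate}
\end{prop}

\begin{prop}\label{P:B}
For each dyadic $\tau\leq1$ there is a closed subspace $X_\tau\subseteq M$
of codimension $O(\tau^{-n'})$ such that for every unit vector
$f\in X_\tau$ there is $\tilde f\in M$ with $\|\tilde f\|_*\lesssim1$ and
$\|QS_1^*(f-\tilde f)\|\lesssim\sqrt\tau$.
\end{prop}

\begin{lem}\label{L:Q}
$Q\Lambda^{-1/2}\in\cL^{2n,\infty}$.
\end{lem}

The lemma is proved in Section \ref{S:quot}. We first deduce the theorems,
using the following form of the min-max principle: if
$\dist(Af,Y)\leq\epsilon\|f\|$ for all $f$ in a subspace $X$, then
$\sigma_j(A)\leq\epsilon$ for $j>\operatorname{codim}X+\dim Y$.

\begin{proof}[Proof of Theorem \ref{T:A}]
By Lemma \ref{L:Q} there is a space $Y_\tau$ of dimension $O(\tau^{-n})$
with $\dist(Qg,Y_\tau)\lesssim\sqrt\tau\|g\|_{s-1}$ for all $g$.
Propositions \ref{P:B} and \ref{P:A}(a) give
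$\dist(QS_1^*f,Y_\tau)\lesssim\sqrt\tau\|f\|$ on $X_\tau$. Thus
$\sigma_j(QS_1^*P_M)\lesssim\sqrt\tau$ for $j\geq C\tau^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
Let $\tau$ be small and dyadic, $L_0=\lceil\log^2\tau\rceil$ and
$L=L_0/\tau$. Apply Propositions \ref{P:B} and \ref{P:A}(b) to a unit
vector $f\in X_\tau$, and truncate the Taylor series of $p$ at degree $L$.
We get $p\in\cP_L^\ell$ with
$$
\|QS_1^*(f-Gp)\|\lesssim\sqrt\tau,\qquad\|Gp\|\lesssim1,\qquad
\|p\|\leq\tau^{-\gamma},
$$
for a fixed $\gamma$. The Taylor polynomial $G'$ of $G$ of degree $L_0$
differs from $G$ by $O(\tau^{\gamma+1})$ in multiplier norm. Put
$\Gamma=\binom{G'}{\tau^\gamma\mathbf1}$, so that $\|\Gamma p\|\lesssim1$,
and let $P_l$ be the projection of $H_s\otimes\C^{r+\ell}$ onto
$\Gamma\cP_l^\ell$.

The range of $P_l-P_{l-1}$ has dimension $\ell e_l$, where
$e_l=\binom{l+d-1}{d-1}$, and consists of polynomials of degree at most
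$l+L_0$. Hence $\tr P_{2L}\Lambda^{-2}\lesssim L^{d-2}\log L$ and
$\tr P_{2L}\Lambda^{-1}\lesssim L^{d-1}$. Choose $J\in(L,2L]$ with
$\tr(P_J-P_{J-1})\Lambda^{-1}\lesssim L^{d-2}$, and set
$Z_i=(\mathbf1-P_J)S_i^*P_J$. Since $P_JS_iP_{J-1}=S_iP_{J-1}$,
$$
\tr Z_i^*Z_i\leq\tr P_JS_iS_i^*-\tr P_{J-1}S_i^*S_i.
$$
Now $\sum S_iS_i^*\leq\mathbf1+C\Lambda^{-1}$ and
$\sum[S_i^*,S_i]\geq(d-1)\Lambda^{-1}-C\Lambda^{-2}$. Therefore
$$
\sum_i\tr Z_i^*Z_i\leq\ell e_J-\ell\sum_{l<J}\frac{(d-1)e_l}{l+L_0+1}
+CL^{d-2}\log L\lesssim L_0L^{d-2}\log L,
$$
because $e_J=1+\sum_{l<J}(d-1)e_l/(l+1)$. So $Z_1$, which does not depend
on $f$, is within $\sqrt\tau$ of an operator of rank
$O(\tau^{1-d}|\log\tau|^{2d})$.

Finally, $S_1^*\Gamma p=\Gamma p'+Z_1\Gamma p$ with $p'\in\cP_J^\ell$ and
$\|\Gamma p'\|\lesssim1$, whence $\|p'\|\lesssim\tau^{-\gamma}$. Taking
the $\C^r$-component gives $QS_1^*Gp=Q(Z_1\Gamma p)_1+O(\tau)$. Thus
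$\sigma_j(QS_1^*P_M)\lesssim\sqrt\tau$ for
$j\geq C\tau^{1-d}|\log\tau|^{2d}$.
\end{proof}

\subsection{Uniform division}
We start with two crude estimates, valid for some $\gamma_0>0$.
\begin{enumerate}
\item[(D1)] Every $f\in M$ equals $Gq$ with $q$ holomorphic in $\B$ and
$|q|\lesssim\rho^{-\gamma_0}\|f\|_s$.
\item[(D2)] If $\rho(b)$ is small and $\dist(b,V)>8\sqrt{\rho(b)}$, then
$G$ has a holomorphic right inverse $Y$ on $|z-b|<2\sqrt{\rho(b)}$ with
$|Y|\lesssim\rho(b)^{-\gamma_0}$.
\end{enumerate}
For (D1), $M\subseteq G\cO(\B)^\ell$ since the latter is closed in
$\cO(\B)^r$. Siu \cite[Theorem 2]{Siu} proved that if $G$ is holomorphic
near the closure of a bounded Stein domain and $Gq$ has polynomial growth
there, then $q$ can be chosen of polynomial growth. The Baire category and
open mapping theorems make the exponent and the constant uniform on $M$.
For (D2), \L ojasiewicz's inequality bounds $\sum|g_j|$, $g_j$ being the
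$r\times r$ minors of $G$, from below by a power of $\rho(b)$ on
$|z-b|<4\sqrt{\rho(b)}$. Skoda's $L^2$ division theorem \cite{Sko} solves
$\sum g_jh_j=1$ there with $L^2$ norms bounded by a power of $1/\rho(b)$,
and Cramer's rule gives $Y$.

Fix an even integer $D\geq2(\gamma_0+d+1)$. For $a\in\B$ put
$$
A_a(x)=a+\rho(a)x''+\sqrt{\rho(a)}\,x',\qquad U(a)=A_a\{|x|<1/4\},
$$
where $x''$ is the projection of $x$ on $\C a$ and $x'=x-x''$. On
$|x|<1/4$ the pullback of the Bergman metric by $A_a$ is uniformly
comparable with the Euclidean metric. Let $G_a$ be the Taylor polynomial
of $G$ at $a$ of degree $D$, so that
\begin{equation}\label{E:tay}
|(G-G_a)(A_ax)|\lesssim\rho(a)^{(D+1)/2}|x|^{D+1}\qquad(|A_ax|\leq R_0).
\end{equation}
We work with the injective polynomial matrices
$$
\Gamma_a(x)=\begin{pmatrix}G_a(A_ax)\\\rho(a)^{D/2}\mathbf1_\ell\end{pmatrix}
$$
and the spaces $W_a^k=\Gamma_a\cP_k^\ell$. Fix an inner product on the
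polynomials. For $p$ of bounded degree let $|p|_a$ be the norm of
$\Gamma_a\,(p\circ A_a)$. By \eqref{E:tay} and the equivalence of norms in
finite dimensions, for each fixed small $c$,
\begin{equation}\label{E:pa}
|p|_a\asymp\sup_{\beta(a,c)}\bigl(|Gp|+\rho^{D/2}|p|\bigr).
\end{equation}

Let $\mathcal X$ be the set of all sequences $W=(W^k)_{k\geq0}$ of
subspaces $W^k\subseteq\cP_{k+D}^{r+\ell}$ with $\dim W^k=\ell\dim\cP_k$
and $\cP_1W^k\subseteq W^{k+1}$. It is a compact subset of a product of
Grassmannians, it is invariant under translations of $\C^d$, and it
contains every $W_a$. Let $\cW\subseteq\cO^{r+\ell}$ be the sheaf
generated by $\bigcup W^k$. Consider the complex
\begin{equation}\label{E:kos}
0\to\Omega^d\otimes W^{k-d}\xrightarrow{\iota}\cdots\xrightarrow{\iota}
\Omega^1\otimes W^{k-1}\xrightarrow{\iota}\cO\otimes W^k\to\cW\to0 .
\end{equation}
Its sections are holomorphic forms in $x$ whose values are polynomials in
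a second variable $\xi$. The map $\iota$ is contraction with
$2\pi\sqrt{-1}\sum(x_i-\xi_i)\partial/\partial x_i$, and the map to $\cW$
sets $\xi=x$.

\begin{lem}\label{L:div}
There is $k_0\geq d$ such that \eqref{E:kos} is exact for all $k\geq k_0$
and $W\in\mathcal X$. Given $k\geq k_0$ and $c>0$, there are $c',C>0$ such
that for all $W\in\mathcal X$ and $|x_0|\leq1$ the following holds: a
section of the image of any map in \eqref{E:kos}, bounded by $1$ on
$|x-x_0|<c$, has a preimage bounded by $C$ on $|x-x_0|<c'$.
\end{lem}

\begin{proof}
Let $\mathsf S=\C[\xi_0,\dots,\xi_d]$. For a graded $\mathsf S$-module $T$
form the complex with terms $\Omega^j\otimes T_{k-j}$, using
$x_i\xi_0-\xi_i$ in place of $x_i-\xi_i$, and with last term
$\cO\otimes_{\C[x]}T/(\xi_0-1)T$. This is an exact functor of $T$. If $T$
is free on generators of degree at most $k$ the complex is exact, as one
sees by expanding in powers of $\xi-x$: it splits into graded pieces of
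the augmented Koszul complex. So it is exact whenever $T$ has a finite
resolution by such modules.

Homogenization embeds $\bigoplus W^k$ in $\mathsf S(D)^{r+\ell}$, with a
Hilbert function independent of $W$. The graded Betti numbers of a
submodule of a free module are at most those of the lexicographic
submodule with the same Hilbert function \cite{Par}. This gives $k_0$.

For the estimate we may take $x_0=0$ and, by compactness, $W$ close to a
fixed $W_0$. With continuously varying bases, the maps in \eqref{E:kos}
are polynomial matrices depending continuously on $W$. We use Cartan's
theorem on privileged neighborhoods \cite[II.D]{GR}. Given finitely many
holomorphic matrices, there is a closed polydisc
$\Delta\subset\{|x|<c\}$, in suitable linear coordinates, such that each
vector $h$ holomorphic near $\Delta$ whose germ at $0$ lies in the range
of one of them has a preimage holomorphic near $\Delta$ of sup norm at
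most $C\sup_\Delta|h|$. Apply this to the maps for $W_0$.

If $\phi,\psi$ are consecutive maps for $W_0$, with $\psi\phi=0$, it
follows that for each $y$ there is $y_1$ with
$\|y-\phi y_1\|\leq C\|\psi y\|$ and $\|y_1\|\leq C\|y\|$, in sup norm on
$\Delta$. For $W$ near $W_0$ the corresponding maps then satisfy
$$
\|y-\phi'y_1\|\leq C\|\psi'y\|+\tfrac12\|y\|.
$$
Since $\psi'\phi'=0$, the infimum of the norm on $y+\ker\psi'$ is at most
$2C\|\psi'y\|$. A section of the image of $\psi'$ over $|x|<c$ has some
preimage there by Cartan's Theorem B, and the estimate follows.
\end{proof}

With Montel's theorem, the lemma shows that if $W_j\to W$, then a limit of
uniformly bounded sections of $\cW_j$ on $|x-x_0|<c$ is a section of $\cW$
on $|x-x_0|<c'$.

\subsection{Local approximation}\label{S:approx}
From now on $k=k_0+2d+1$ and $m=k+D+1$. For $f\in M$ put
$$
E(a)=\min_{p\in\cP_k^\ell}\ \sup_{U(a)}\bigl(|f-Gp|+\rho^{D/2}|p|\bigr).
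$$
Let $\pi_b$ be the orthogonal projection of $\cP_{k_0+D}^{r+\ell}$ onto
$W_b^{k_0}$. For $|b|\geq1/2$ let $\hat b=b/|b|$ and
$\theta(b)=\|(\mathbf1-\pi_b)\partial_{\hat b}\pi_b\|$, where
$\partial_{\hat b}$ is the directional derivative. The exceptional set is
$$
\cE=\{b\in\B:\ |b|\geq1/2,\ \theta(b)\geq\theta_0,\
\dist(b,V)\leq8\sqrt{\rho(b)}\},
$$
with $\theta_0$ given by the next lemma.

\begin{lem}\label{L:step}
There are $K\geq8$, $\theta_0\in(0,1/2)$ and $C$ with the following
property. Let $f\in M$, $b\notin\cE$ and $\rho(b)\leq\theta_0$. Let $a$ be
the point on the radius through $b$ with $\rho(a)=\rho(b)/K$, and let
$\tilde U(b)$ be the convex hull of $U(a)\cup U(b)$. Then
$$
E(a)\leq K^{-d}E(b)+C\omega(b),\qquad
\omega(b)=\rho(b)^m\sup_{\tilde U(b)}|\nabla^mf|+\rho(b)^d\|f\|_s .
$$
\end{lem}

\begin{proof}
Fix a large $K$; in this proof, constants and ``fixed'' radii do not
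depend on $K$. If no $\theta_0,C$ work, then after normalizing $f$ we
obtain a sequence of pairs $(f,b)$, whose index we suppress, with
$$
\rho(b)\to0,\qquad E(a)=K^{-d},\qquad E(b)\leq1,\qquad\omega(b)\to0,
$$
such that either (1) $\theta(b)\to0$, or (2) $\dist(b,V)>8\sqrt{\rho(b)}$
throughout. Let $p$ attain $E(b)$ and put
$h_b=(f\circ A_b,0)-\Gamma_b\,(p\circ A_b)$. By \eqref{E:tay} and (D1),
on $|x|<1/4$ these functions are bounded and differ by $o(1)$ from the
sections $\Gamma_b\,((q-p)\circ A_b)$ of $\cW_b$. Pass to a subsequence
along which $W_b\to W$, $\hat b\to e$, and $h_b\to h$ locally uniformly.
Then $h$ is a section of $\cW$ on a ball of fixed radius about $0$.

The points $x_b=A_b^{-1}a$ tend to $x_0=\lambda e$, where
$\lambda=(1-K^{-1})/2$, and $A_b^{-1}U(a)$ lies within $K^{-1/2}/4$ of
$x_b$. Since $m>k+D$ and $\omega(b)\to0$, we have
$\partial_{\hat b}^mh_b\to0$ uniformly on $A_b^{-1}\tilde U(b)$. Taylor's
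formula on the segments $[x-x_b,x]$ shows that $h_b-h^\sharp\to0$
uniformly on $A_b^{-1}U(a)$, where
$$
h^\sharp(x)=\sum_{j<m}\frac{\lambda^j}{j!}(\partial_e^jh)(x-x_0).
$$
Note that $|h^\sharp|\leq C$ on $|x-x_0|<1/8$.

On a ball of fixed radius about $x_0$ there is a section $h'$ of $\cW$,
bounded by $C$, with the same $\C^r$-component $h_1^\sharp$ as $h^\sharp$.
Indeed, in case (1), $W^{k_0}$ is invariant under $\partial_e$, hence
under translation along $e$. The same then holds for $\cW$, and we take
$h'=h^\sharp$. In case (2) we take $h'=(h_1^\sharp,0)$, which by (D2) and
\eqref{E:tay} is the uniform limit of the sections
$\Gamma_b\,(Y\circ A_b)h_1^\sharp$.

By Lemma \ref{L:div}, $h'$ lifts to a $W^{k_0}$-valued function bounded by
$C$ on a ball of fixed radius about $x_0$. Replace the lift by its Taylor
polynomial of degree $2d+1$ at $x_0$. This gives $w\in W^k$, of norm at
most $C$, with $|h'-w|\leq CK^{-d-1}$ on $|x-x_0|\leq K^{-1/2}$. Choose
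$p'\in\cP_k^\ell$ with $\Gamma_b\,(p'\circ A_b)\to w$. On $U(a)$ we then
have
$$
|f-G(p+p')|\leq CK^{-d-1}+o(1),\qquad\rho^{D/2}|p+p'|\leq CK^{-D/2}.
$$
Hence $K^{-d}\leq CK^{-d-1}$, which is false for large $K$.
\end{proof}

We deduce the Hardy type inequality
\begin{equation}\label{E:hardy}
\int\rho^sE^2\,d\nu\lesssim\|f\|_*^2,\qquad f\in M.
\end{equation}
Let $I_\epsilon<\infty$ be the integral over $\rho>\epsilon$. The region
$\rho>\theta_0/K$ contributes $O(\|f\|_s^2)$. In the rest, substitute $b$
for $a$; then $\rho(a)^sd\nu(a)\leq(2K)^d\rho(b)^sd\nu(b)$. Use Lemma
\ref{L:step} when $b\notin\cE$, and $E(a)\leq\sup_{\tilde U(b)}|f|$ when
$b\in\cE$. The sets $\tilde U(b)$ have bounded Bergman diameter, and
$\delta\leq\rho$ on $\cE$. Also
$\int\rho^s\omega^2d\nu\lesssim\|f\|_s^2$ by \eqref{E:norm}. Thus
$I_\epsilon\leq2^{d+1}K^{-d}I_\epsilon+C\|f\|_*^2$, and \eqref{E:hardy}
follows.

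\subsection{An integral formula with values in $M$}
If $t\geq-1$ and $\|h\|_{t+2},\|h'\|_{t+2}$ are finite, then
\begin{equation}\label{E:hank}
\|S_1^*h-h'\|_t^2\lesssim\|h\|_{t+2}^2+
\int\rho^{t+2m}|\bar z_1\Lambda^mh-\Lambda^mh'|^2\,d\nu .
\end{equation}
Indeed, $\Lambda^mh$ and $\Lambda^mh'$ are integrable for
$\rho^{t+2m}d\nu$, and the Bergman projection for that measure sends
$\bar z_1\Lambda^mh-\Lambda^mh'$ to
$(N+t+2m)^{-1}\partial_1\Lambda^mh-\Lambda^mh'$. In degree $l$ the
operator $(N+t+2m)^{-1}\partial_1\Lambda^m$ differs from $\Lambda^mS_1^*$
by $O(l^{m-2})\partial_1$. Now use \eqref{E:norm}.

Put $\varkappa=\varkappa(\zeta,z)=\rho(z)/(1-\ip\zeta z)$ and
$\B_z=\{|\zeta|<1+c\rho(z)\}$, where $c=\min(1/4,R_0-1)$. For
$\zeta\in\B_z$ we have $1+|A_z^{-1}\zeta|\lesssim|\varkappa|^{-1}$.

\begin{lem}\label{L:mol}
Let $t\geq0$ and $\gamma>m+t+d$. Let $h_z$, $z\in\B$, be a measurable
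family of holomorphic functions with
$|h_z|\leq\epsilon(z)|\varkappa(\cdot,z)|^\gamma$ on $\B_z$. Then
$h=\int h_z\,d\nu(z)$ and $h'=\int\bar z_1h_z\,d\nu(z)$ satisfy
$$
\|h\|_t^2+\|h'\|_t^2+\|S_1^*h-h'\|_{t-1}^2\lesssim
\int\rho^t\epsilon^2\,d\nu .
$$
\end{lem}

\begin{proof}
Cauchy's estimates give
$|\Lambda^mh_z|\lesssim\rho(z)^{-m}\epsilon(z)|\varkappa|^\gamma$ on $\B$.
For $a,b>d/2$ the kernel $\rho(\zeta)^a\rho(z)^b|1-\ip\zeta z|^{-a-b}$ is
bounded on $L^2(d\nu)$, by Schur's test with $\rho^{d/2}$ and
\cite[1.4.10]{Rud}. With \eqref{E:norm} this bounds the first two terms.
For the third use \eqref{E:hank} with $t-1$, together with
$|\zeta_1-z_1|\lesssim\rho(z)^{1/2}|\varkappa|^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:A}]
Write $f=Gq$ as in (D1) and put $\epsilon=E+\rho^d$. By \eqref{E:hardy},
$\int\rho^s\epsilon^2d\nu\lesssim1$.

\emph{Step 1: patching.} Transport Lemma \ref{L:div} by $A_a$ and the
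injective map $p\mapsto\Gamma_a\,(p\circ A_a)$. We obtain the same
statement, uniformly in $a$, for holomorphic $j$-forms in $z$ on small
balls $\beta(a,c)$ with values in $\cP_{k-j}^\ell$, the values being
polynomials in $\zeta$. Here $\iota$ is contraction with
$2\pi\sqrt{-1}\sum(z_i-\zeta_i)\partial/\partial z_i$, and the last map,
which sets $\zeta=z$, is onto $\cO^\ell$. Forms are measured by the
Bergman metric and $|\cdot|_a$, and a section $q'$ of $\cO^\ell$ by
$|Gq'|+\rho^{D/2}|q'|$. Choose radii $c_{-1}>c_0>\dots>c_d$ such that
$\beta(a,2c_{-1})\subseteq U(a)$ and such that data on
$\beta(a,c_{j-1}/2)$ have bounded preimages on $\beta(a,c_j)$.

Let $\chi_\alpha$ be a smooth partition of unity on $\B$, with bounded
overlap and bounded Bergman gradients, supported in balls
$\beta(a_\alpha,c_d/4)$. Let $p_\alpha\in\cP_k^\ell$ minimize the supremum
of $|f-Gp|+\rho^{D/2}|p|$ over $\beta(a_\alpha,c_{-1})$. The minimum is at
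most $E(z)$ for each $z\in\operatorname{supp}\chi_\alpha$. Lifting
$q-p_\alpha$ and adding $p_\alpha$, we get a holomorphic
$F_\alpha:\beta(a_\alpha,c_0)\to\cP_k^\ell$ with $F_\alpha(z)(z)=q(z)$.

For $1\leq j\leq d$ and indices whose supports have a common point, solve
successively
$$
\iota F_{\alpha_0\dots\alpha_j}=
\sum_{l=0}^j(-1)^lF_{\alpha_0\dots\widehat{\alpha_l}\dots\alpha_j}
\quad\text{on }\beta(a_{\alpha_0},c_j).
$$
This is possible because the right side is a cycle on
$\beta(a_{\alpha_0},c_{j-1}/2)$. By \eqref{E:pa} and Lemma \ref{L:div},
$F_\alpha-p_\alpha$, $p_{\alpha_0}-p_{\alpha_1}$ and
$F_{\alpha_0\dots\alpha_j}$ are all $O(\epsilon(z))$, for any $z$ common
to the supports involved. Put
$$
F^{(j)}=\sum\chi_{\alpha_0}\db\chi_{\alpha_1}\wedge\dots\wedge
\db\chi_{\alpha_j}\wedge F_{\alpha_0\dots\alpha_j},\qquad
F=\sum_{j=0}^d(-1)^{j(j+1)/2}F^{(j)}.
$$
Since $\sum\db\chi_\alpha=0$, we have
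$\iota F^{(j+1)}=(-1)^{j+1}\db F^{(j)}$. Thus
\begin{equation}\label{E:F}
(\iota-\db)F=0,\qquad F^{(0)}(z)(z)=q(z),\qquad
|F(z)-p_\alpha|_z\lesssim\epsilon(z),
\end{equation}
the last for $z\in\operatorname{supp}\chi_\alpha$.

\emph{Step 2: the formula.} Fix $\zeta\in\B$. Let $\Psi$ be a smooth sum
of $(j,j)$-forms on $\B$ whose coefficients tend to $0$ at the sphere,
with $(\iota-\db)\Psi=0$. Then $\int\Psi_{d,d}=\Psi_{0,0}(\zeta)$. This is
Stokes' theorem for the product of $\Psi$ with the full
Bochner--Martinelli form; see \cite{And}. The form
$\varpi=\frac{\sqrt{-1}}{2\pi}\partial\db\log(1/\rho)$ is bounded in the
Bergman metric and satisfies $(\iota-\db)(\varkappa^{-1}-\varpi)=0$. For
large $\gamma$ put
$$
\Theta=(\varkappa^{-1}-\varpi)^{-\gamma-m}
=\sum_{j=0}^d\binom{\gamma+m+j-1}{j}\varkappa^{\gamma+m+j}\varpi^j .
$$
Let $J_zf$ be the Taylor polynomial of $f$ at $z$ of degree $k+D$, and
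define
$$
f_z(\zeta)\,d\nu(z)=(G(\zeta)F\wedge\Theta)_{d,d},\qquad
f_z^0(\zeta)\,d\nu(z)=J_zf(\zeta)\,\Theta_{d,d}.
$$
For $z\in\operatorname{supp}\chi_\alpha$ we have
$$
GF-J_zf=G(F-p_\alpha)-J_z(f-Gp_\alpha)+(1-J_z)\bigl((G-G_z)p_\alpha\bigr).
$$
By \eqref{E:tay}, \eqref{E:F} and Cauchy's estimates, each term is
$O(\epsilon(z)(1+|A_z^{-1}\zeta|)^m)$ on $\B_z$. Therefore
\begin{equation}\label{E:fz}
|f_z-f_z^0|\lesssim\epsilon(z)|\varkappa|^\gamma,\qquad
|f_z^0|\lesssim\sup_{U(z)}|f|\,|\varkappa|^\gamma\qquad\text{on }\B_z .
\end{equation}
Since $f$ and $\epsilon$ have polynomial growth, the forms $GF\wedge\Theta$
and $J_zf\,\Theta$ vanish at the sphere for fixed $\zeta\in\B$. The
formula above gives $f=\int f_z\,d\nu=\int f_z^0\,d\nu$.

\emph{Step 3: the estimates.} For a shell $I=\{\tau'<\rho\leq\tau\}$,
$0\leq\tau'<\tau\leq1$, put $f_I=\int_If_z\,d\nu$ and
$h_I=\int_I\bar z_1f_z\,d\nu$. We claim that
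\begin{equation}\label{E:shell}
\|f_I\|_s+\|h_I\|_s+\|S_1^*f_I-h_I\|_{s-1}
+\tau^{-1/2}\|S_1^*f_I-h_I\|_s\lesssim1 .
\end{equation}
The contribution of $f_z-f_z^0$ is bounded by \eqref{E:fz} and Lemma
\ref{L:mol}, with $t=s$ and $t=s+1$. The contributions of $f_z^0$ are
linear operators applied to $f$. Lemma \ref{L:mol}, with $t=d+1$ and
$t=d+2$, bounds them by $C\|f\|_{d+1}$ when $s$ is replaced by $d+1$ in
the norms in \eqref{E:shell}. By rotation covariance, each of these
operators preserves degree or lowers it by one. Hence the same bounds hold
at the index $s$, and \eqref{E:shell} is proved.

If $\tau'>0$, then $f_I$ and $h_I$ have the form $Gp$ with $p$ holomorphic
and bounded by $C(\tau')^{-C}$ on $|\zeta|<1+c\tau'$. So they lie in $M$.
Letting $\tau'\to0$ and using weak compactness, we see that they lie in
$M$ for $\tau'=0$ too. Now (a) follows on taking $I=\B$. For (b) take
$I=\{\rho\leq\tau\}$ and $Gp=f-f_I=f_{\{\rho>\tau\}}$.
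\end{proof}

\subsection{The exceptional set}
A \emph{$t$-box} is a set $\{z\in\B:|1-\ip z\xi|\leq Ct\}$ with $|\xi|=1$.
A set is \emph{$t$-separated} if $|1-\ip b{b'}|\geq t$ for any two of its
points.

\begin{lem}\label{L:geo}
\begin{enumerate}
\item[(i)] For $0<t\leq1$ the set $\{\delta\leq t\}$ is covered by
$O(t^{-n'})$ $t$-boxes with $t$-separated centers.
\item[(ii)] For each $\epsilon>0$ there are $\eta\in(0,1)$ and $C$ such
that, for every $z\in\B$, the set
$$
I_z=\{|1-\ip bz|:\ b\in\cE,\ |\im\ip bz|>\epsilon|1-\ip bz|+\rho(b)/\eta\}
$$
meets at most $C$ of the intervals $[2^j,2^{j+1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that along any $C^1$ path $b$ in $\cE$, with $\rho=\rho(b)$
and $\pi=\pi_b$,
\begin{equation}\label{E:hor}
|\ip{\dot b}b|\lesssim\rho\|\dot\pi\|+|\dot\rho|+\sqrt\rho\,|\dot b| .
\end{equation}
Fix $p\in\cP_{k_0}^\ell$ and let
$w=(G_bp,\rho^{D/2}p)\circ A_b\in W_b^{k_0}$. The derivative of $G_b(z)$
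at fixed $z$ is $O(|\dot b||z-b|^D)$. The motion of $A_b$ contributes to
$\dot w$ the derivative of $w$ along an affine vector field, equal to the
constant field $\rho^{-1}\ip{\dot b}{\hat b}\hat b$ up to coefficients of
size $O(|\dot\rho|/\rho+|\dot b|/\sqrt\rho)$. Thus
$$
\dot w=\rho^{-1}\ip{\dot b}{\hat b}\,\partial_{\hat b}w
+O(|\dot\rho|/\rho+|\dot b|/\sqrt\rho)\|w\|.
$$
Since $(\mathbf1-\pi)\dot w=\dot\pi w$ and $\theta(b)\geq\theta_0$, we get
\eqref{E:hor}.

The set $\cE$ and the map $b\mapsto\pi_b$ are definable in the o-minimal
structure $\mathbb R_{\rm an}$. We use three standard facts \cite{DM}.
Definable choice holds. In a definable family of subsets of $\mathbb R$,
the number of components is bounded. In a definable family of real
functions on such sets, each function is piecewise $C^1$ and monotone with
a bounded number of pieces; so if the family is bounded, the integrals of
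the moduli of the derivatives are bounded.

(i) We may assume that $t$ is small. It suffices to cover
$\cE_t=\cE\cap\{\rho\leq4t\}$ by $O(t^{-n'})$ boxes, since we can then
thin the centers and enlarge the boxes. Consider tubes
$\{\dist(b,\C\xi)\leq C\sqrt t\}$, $|\xi|=1$. The ball is covered by
$O(t^{1-d})$ of them. The set $\cE_t$ is also covered by $O(t^{-n})$ of
them, because it lies within $16\sqrt t$ of $V$, and $V$ is covered by
$O(t^{-n})$ Euclidean balls of radius $\sqrt t$.

In one tube write $b=\lambda\xi+y$ with $y\perp\xi$, so that
$|\lambda|=1-O(t)$ on $\cE_t$. Along a path in this part of $\cE_t$,
\eqref{E:hor} gives
$$
|\dot\lambda|\lesssim
t\bigl(\|\dot\pi\|+|\dot\rho|/t+|\dot y|/\sqrt t\bigr).
$$
Choose $b$ definably as a function of $\xi$, $t$ and $\arg\lambda$, and
integrate in $\arg\lambda$. As $\pi$, $\rho/t$ and $y/\sqrt t$ are
bounded, the set of values of $\arg\lambda$ has length $O(t)$. It has
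boundedly many components, so $O(1)$ boxes suffice for each tube.

(ii) For $t\in I_z$ choose, definably in $(z,t)$, a point $b$ as in the
definition of $I_z$ with $|1-\ip bz|=t$. Put
$$
y=(b-z)/\sqrt t,\qquad\lambda=\rho(b)/t,\qquad\mu=\im\ip bz/t.
$$
Then $|y|\leq\sqrt2$, $\lambda\leq\eta$ and $\epsilon<|\mu|\leq1$. Suppose
that $t(|\dot y|+|\dot\lambda|+|\dot\mu|+\|\dot\pi\|)\leq\eta$ at some
$t$. There $|\dot b|\lesssim t^{-1/2}$ and $|\dot\rho|\leq2\eta$, so
$|\ip{\dot b}b|\lesssim\sqrt\eta$ by \eqref{E:hor}. Also
$\im\ip{\dot b}{b-z}=\im\ip{t\dot y}y=O(\eta)$. Hence
$$
\mu+t\dot\mu=\im\ip{\dot b}z=O(\sqrt\eta),
$$
which contradicts $|\mu|>\epsilon$ if $\eta$ is small. For such $\eta$,
$$
\eta\int_{I_z}\frac{dt}t\leq
\int_{I_z}(|\dot y|+|\dot\lambda|+|\dot\mu|+\|\dot\pi\|)\,dt\leq C.
$$
Since $I_z$ has boundedly many components, (ii) follows.
\end{proof}

\begin{lem}\label{L:uv}
For each dyadic $\tau\leq1$ there are holomorphic functions $u,w$ on $\B$
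such that $|1-w|\lesssim(\delta/(\tau+\delta))^d$ and
$$
|N^jw|\lesssim\tau(\tau+\delta)^{-j-1},\qquad
|\bar z_1N^jw-N^ju|\lesssim\sqrt\tau\,(\tau+\delta)^{-j}
\qquad(0\leq j\leq m).
$$
\end{lem}

\begin{proof}
Let $\gamma=m+d+2$. Choose $\epsilon<1/100$ so that $\re y>0$ and
$|\im y|\leq2\epsilon|y|$ imply $\re y^{-\gamma}\geq|y|^{-\gamma}/2$, and
take $\eta$ from Lemma \ref{L:geo}. For dyadic $t\leq\tau$ let $Z_t$ be a
maximal $t$-separated subset of $\cE\cap\{\rho\leq\epsilon\eta t\}$, and
put
$$
\phi_{t,b}(z)=\Bigl(\frac t{t+1-\ip zb}\Bigr)^\gamma,\qquad
\Phi_t=\sum_{b\in Z_t}\phi_{t,b}.
$$
For $\lambda\geq1$, only $O(\lambda^d)$ points $b\in Z_t$ satisfy
$|1-\ip zb|\leq\lambda t$. Hence
\begin{equation}\label{E:phi}
\sum_{b\in Z_t}|\phi_{t,b}(z)|\Bigl(1+\frac{|z-b|}{\sqrt t}\Bigr)
\lesssim\Bigl(\frac t{t+\delta(z)}\Bigr)^{m+1}.
\end{equation}
By maximality, $\sum_b|\phi_{t,b}(z)|\geq5^{-\gamma}$ when
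$\delta(z)<\epsilon\eta t/2$.

If $\re\phi_{t,b}(z)<|\phi_{t,b}(z)|/2$, then
$|\im\ip bz|>\epsilon|1-\ip bz|+\epsilon t$. So $|1-\ip bz|$ belongs to
$I_z$ and exceeds $\epsilon t$. For each interval $[\lambda,2\lambda]$,
the pairs $(t,b)$ of this kind with $|1-\ip bz|$ in that interval
contribute at most
$C\sum_{t<2\lambda/\epsilon}(1+\lambda/t)^{d-\gamma}\leq C$ to
$\sum|\phi_{t,b}(z)|$. By Lemma \ref{L:geo}(ii), all such pairs together
contribute $O(1)$. Consequently
$$
\re\sum_{t<t'\leq\tau}\Phi_{t'}\geq c\log\frac{\tau+\delta}{t+\delta}-C.
$$
For a large constant $A$, the functions
$v_t=\exp(-A\sum_{t<t'\leq\tau}\Phi_{t'})$ therefore satisfy
$|v_t|\lesssim((t+\delta)/(\tau+\delta))^{m+1}$. Put
$$
\psi_{t,b}=v_t\,\phi_{t,b}\,\frac{1-e^{-A\Phi_t}}{\Phi_t},\qquad
w=\sum_{t,b}\psi_{t,b},\qquad u=\sum_{t,b}\bar b_1\psi_{t,b}.
$$
We have $|N^j\phi_{t,b}|\lesssim t^{-j}|\phi_{t,b}|$ and
$|N^j\Phi_{t'}|\lesssim(t')^{-j}$, so
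$|N^j\psi_{t,b}|\lesssim t^{-j}|v_t||\phi_{t,b}|$. By \eqref{E:phi},
$$
\sum_b|N^j\psi_{t,b}|\Bigl(1+\frac{|z-b|}{\sqrt t}\Bigr)
\lesssim t^{-j}\Bigl(\frac t{\tau+\delta}\Bigr)^{m+1}.
$$
Summing over $t\leq\tau$ gives the last two estimates. The first holds
because $\sum_b\psi_{t,b}=v_t-v_{t/2}$, so that $1-w=\lim_{t\to0}v_t$.
\end{proof}

\begin{lem}\label{L:poin}
For each dyadic $\tau\leq1$, the inequality
$$
\int\rho^s\Bigl(\frac\rho{\tau+\delta}\Bigr)^{2d}|f|^2\,d\nu
\lesssim\|f\|_s^2
$$
holds on a closed subspace of $H_s\otimes\C^r$ of codimension
$O(\tau^{-n'})$.
\end{lem}

\begin{proof}
For dyadic $\mu\geq1$ let $f_\mu$ be the part of $f$ on which
$\mu\leq\Lambda<2\mu$. For each dyadic $t\in[\tau,1]$, require
$\sum_{\mu\leq1/t}f_\mu$ to vanish to order $d$ at the centers $\xi$ of
the boxes of Lemma \ref{L:geo}(i). These are $O(\tau^{-n'})$ conditions in
all. Let $\|\cdot\|_{(t)}$ be the $L^2$ norm for the measure
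$\rho^s(\rho/t)^{2d}d\nu$ on $\{\delta\leq t\}$. If $\mu>1/t$, then
$\|f_\mu\|_{(t)}\lesssim(\mu t)^{-d}\|f_\mu\|_s$ by \eqref{E:norm}.

Let $\mu\leq1/t$, and let $U_\xi$ be the ellipsoid centered at $\xi$ with
semiaxes $C/\mu$ along $\C\xi$ and $C/\sqrt\mu$ in the orthogonal
directions. The $t$-box at $\xi$ lies in $U_\xi$ shrunk by the factor
$\sqrt{\mu t}/2$. So the remainder $g_{\mu,\xi}$ of $f_\mu$ after its
Taylor polynomial of degree $d-1$ at $\xi$ satisfies, on that box,
$$
|g_{\mu,\xi}|^2\lesssim
(\mu t)^d\mu^{d+1}\int_{U_\xi}|f_\mu|^2\,d\mathrm{vol}.
$$
The $U_\xi$ overlap $O((\mu t)^{-d})$ times. They lie in the shell
$||z|-1|\lesssim1/\mu$, over which the integral of $|f_\mu|^2$ is
$O(\mu^{s-d-1}\|f_\mu\|_s^2)$. Each box has measure $O(t^s)$. Hence the
squared norms of the $g_{\mu,\xi}$ on their boxes have sum
$O((\mu t)^s\|f_\mu\|_s^2)$.

Our conditions say that
$\sum_{\mu\leq1/t}f_\mu=\sum_{\mu\leq1/t}g_{\mu,\xi}$ for each $\xi$.
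Therefore
$$
\|f\|_{(t)}\lesssim
\sum_\mu\min\bigl((\mu t)^{s/2},(\mu t)^{-d}\bigr)\|f_\mu\|_s .
$$
The integral in the lemma is $O(\sum_t\|f\|_{(t)}^2)$, and Young's
inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:B}]
Let $X_\tau$ be the intersection of $M$ with the subspace of Lemma
\ref{L:poin}, let $f\in X_\tau$ be a unit vector, and take $u,w$ from
Lemma \ref{L:uv}. Since $N^ju$ and $N^jw$ are bounded for $j\leq m$,
\eqref{E:norm} shows that the dilates of $u$ and $w$ are uniformly bounded
multipliers. Hence $uf,wf\in M$. Put
$$
\Xi=\sum_{j=0}^m\Bigl(\frac\rho{\tau+\delta}\Bigr)^j
\rho^{m-j}|\Lambda^{m-j}f| .
$$
Then $\int\rho^s\Xi^2d\nu\lesssim1$: for $j\leq d$ use \eqref{E:norm} and
$m\geq2d$, and for $j>d$ use Cauchy's estimates and Lemma \ref{L:poin}.
Leibniz's rule gives
$$
\rho^m|\Lambda^m(wf)|\lesssim\frac\tau{\tau+\delta}\,\Xi,\qquad
\rho^m|\bar z_1\Lambda^m(wf)-\Lambda^m(uf)|\lesssim\sqrt\tau\,\Xi .
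$$
The first inequality yields $\|wf\|_s\lesssim1$ and
$\|wf\|_{s+2}\lesssim\tau$. The second, with \eqref{E:hank}, then yields
$\|QS_1^*(wf)\|\leq\|S_1^*(wf)-uf\|\lesssim\sqrt\tau$. Finally,
$\tilde f=(1-w)f$ satisfies $\|\tilde f\|_*\lesssim1$, by the bound on
$1-w$ and Lemma \ref{L:poin}.
\end{proof}

\section{Submodules and Quotients}\label{S:quot}

It remains to measure the size of $M^\perp$ and to pass from the
projection to the quotient.

\begin{proof}[Proof of Lemma \ref{L:Q}]
Let $\mathcal F=\cO^r/G\cO^\ell$, fix $1<R_1<R_2<R_0$, and write
$\|f\|_\infty$ for the supremum of $|f|$ on $|z|\leq R_0$. By Noether
normalization, each point of $\{|z|\leq R_2\}$ is the center of a small
polydisc $\Delta$, in suitable affine coordinates
$(z',z'')\in\C^n\times\C^{d-n}$, on which $\mathcal F$ is annihilated by a
Weierstrass polynomial in each $z''_j$, with coefficients depending on
$z'$. Weierstrass division represents the class of $f$ on $\Delta$ by a
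finite sum $\sum_\alpha c_\alpha(z')(z'')^\alpha$, where the $c_\alpha$
depend linearly on $f$ and are $O(\|f\|_\infty)$.

Cover $\{|z|\leq R_2\}$ by finitely many polydiscs $\frac12\Delta$, and
require all the $c_\alpha$ to vanish to order $J$ at the centers. Under
these $O(J^n)$ conditions, the class of $f$ has representatives of size
$O(2^{-J}\|f\|_\infty)$ on each $\frac12\Delta$. On
$\Omega=\{|z|<R_2\}$, the map $\cO(\Omega)^r\to\mathcal F(\Omega)$ is a
continuous surjection of Fr\'echet spaces, with kernel
$G\cO(\Omega)^\ell\subseteq M$ \cite[VIII.A]{GR}. By the open mapping
theorem, $f$ is congruent modulo $M$ to a function of size
$O(2^{-J}\|f\|_\infty)$ on $|z|\leq R_1$. Thus
$\|Qf\|\lesssim2^{-J}\|f\|_\infty$.

For $f\in\cP_L^r$, $L\geq1$, we have $\|f\|_\infty\leq C^L\|f\|$. Taking
$J$ to be a large multiple of $L$, we get $\|Qf\|\leq2^{-L}\|f\|$ on a
subspace of $\cP_L^r$ of codimension $O(L^n)$. On the orthogonal
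complement of $\cP_L^r$ we have $\|\Lambda^{-1/2}\|\leq L^{-1/2}$. So
$\sigma_j(Q\Lambda^{-1/2})\lesssim L^{-1/2}$ for $j\geq CL^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The compression identity of \cite[Proposition 4.1]{Arv} reads
$$
[T_i^*,T_j]Q=Q[S_i^*,S_j]Q-[P_M,S_i]^*[P_M,S_j].
$$
The operator $\Lambda^{1/2}[S_i^*,S_j]\Lambda^{1/2}$ is bounded. So by
Lemma \ref{L:Q} and Theorem \ref{T:A}, each term on the right is a product
of two members of $\cL^{2n,\infty}$, and lies in $\cL^{n,\infty}$. The
self-commutators generate the commutator ideal, which proves (i). Since
$\mathbf1-\sum T_iT_i^*$ is the compression of the compact operator
$\mathbf1-\sum S_iS_i^*$, (ii) follows from \cite[Proposition 1.1]{Arv}.
\end{proof}

The companion identity for the restrictions $B_i=S_i|_M$ is
$$
[B_i^*,B_j]P_M=P_M[S_i^*,S_j]P_M+[P_M,S_j][P_M,S_i]^*.
$$
It shows in the same way that $[B_i^*,B_j]\in\cL^{d,\infty}$.

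\section{Concluding Remarks and Problems}

When $n<d$, Theorem \ref{T:A} gives $[P_M,S_i]\in\cL^{2d-2,\infty}$. This
covers every nonzero $M$ of our class with $r=1$. It also covers the
monomial submodules of \cite{Arv}, once $\C^r$ is replaced by the span of
the coefficients of the generators. When $n=d$, Corollary \ref{C} is
sharp, but the proof of Theorem \ref{T:B} loses a power of a logarithm at
the endpoint, and we have not removed that loss.

\medskip
\noindent{\bf Problem A.} {\em Is $[P_M,S_i]\in\cL^{2d-2,\infty}$ also
when $n=d$?}
\medskip

For $s>d$ the norms $\|\cdot\|_*$ and $\|\cdot\|_s$ are equivalent. In
that case Proposition \ref{P:A}(a) and Douglas's factorization lemma give
the operator inequality
$$
[P_M,S_i]^*[P_M,S_i]\leq C\,Q(1+N)^{-1}Q .
$$
For $s\leq d$ our argument gives the singular value bound that this
inequality would imply, but not the inequality itself.

\medskip
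\noindent{\bf Problem B.} {\em Does the operator inequality hold for
$s=1$?}

\end{document}
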